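\documentclass{amsart}

\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}

\title[]{Local simple connectedness\\of non-collapsing Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-collapsing Ricci limit space is locally simply connected: for any point $x$, any $\epsilon>0$, and all small $r$, there is a simply connected open set between $B_r(x)$ and $B_{(1+\epsilon)r}(x)$. The same holds at the regular points of any $\RCD(K,N)$ space. Two examples show that one can neither take $\epsilon=0$ nor drop the non-collapsing condition.
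\end{abstract}

\maketitle

\section*{Introduction}

A lower Ricci curvature bound says little about the local topology of a Gromov-Hausdorff limit, except at the level of the fundamental group. Sormani and Wei constructed the universal cover of a Ricci limit space \cite{SW1,SW2}. Pan and Wei proved that non-collapsing limit spaces are semi-locally simply connected \cite{PW}, and Wang extended this to all Ricci limit spaces and all $\RCD(K,N)$ spaces \cite{W1,W2}. These theorems contract the loops of a small ball inside a larger ball, which may contain essential loops of its own. They do not produce a simply connected neighborhood, and for general spaces with this property one need not exist (see \cite{Ar}). To our knowledge, such neighborhoods have been available only where the local topology is understood, for example near regular points of non-collapsing limits \cite{CC2} and in low dimensions \cite{ST,BPS,BD}. In general no such description is possible: a non-collapsing limit can have locally infinite topological type \cite{Men}, and a collapsing limit can have no manifold points \cite{HNW,Zh}.

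A space is \textit{locally simply connected} if its simply connected open sets form a basis. A \textit{non-collapsing Ricci limit space} is a pointed limit of complete $n$-manifolds $(M_i,p_i)$ with $\Ric\ge-(n-1)$ and $\vol(B_1(p_i))\ge v>0$. Our main result is the following.

\begin{thmA}
Let $X$ be a non-collapsing Ricci limit space, or more generally an $\RCD(K,n)$ space with reference measure $\mathcal H^n$. Then $X$ is locally simply connected. In fact, for any $x\in X$, any $\epsilon>0$, and all sufficiently small $r>0$, there is a simply connected open set $U$ with
$$B_r(x)\subset U\subset B_{(1+\epsilon)r}(x).$$
\end{thmA}

To compare this with earlier work, recall the module of $1$-contractibility
$$\rho(t,x)=\inf\{\rho\ge t\ |\ \text{every loop in $B_t(x)$ is contractible in $B_\rho(x)$}\}.$$
Pan and Wei showed that $\rho(t,x)/t\to1$ as $t\to0$ in the non-collapsing case, and Wang showed that $\rho(t,x)\to0$ in general. Theorem A replaces the pair of balls in the first statement by a single open set. It also holds under the local assumptions of \cite{PW}.

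\begin{thm}\label{main_local}
Let $(M_i,p_i)$ be Riemannian $n$-manifolds, possibly incomplete, converging to $(X,p)$. Suppose that\\
(1) $B_2(p_i)$ has compact closure and does not meet $\partial M_i$;\\
(2) $\Ric\ge-(n-1)$ on $B_2(p_i)$, and $\vol(B_1(p_i))\ge v>0$.\\
Then the conclusion of Theorem A holds at every $x\in B_1(p)$.
\end{thm}

Both theorems come from a criterion that involves no volume bound.

\begin{defn}
For $x\in X$ and $r>0$, we put
$$e(r,x)=\frac1r\sup_{y\in B_r(x)}\big\{d(x,y)+d(y,X\setminus B_r(x))-r\big\},$$
with $e(r,x)=\infty$ if $B_r(x)=X$. A point $o$ of a space $Y$ is a \textit{pole} if every point of $Y$ lies on a ray starting at $o$.
\end{defn}

\begin{thm}\label{main_pole}
Let $X$ be an $\RCD(K,N)$ space and let $x\in X$. Suppose that $Kr^2\ge-1$, that $0<\delta\le(2000N)^{-2}$, and that $e(t,x)\le\delta$ for all $t\in(0,3r]$. Then there is a simply connected open set $U$ with
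$$B_r(x)\subset U\subset B_{(1+18\delta)r}(x).$$
Consequently, the conclusion of Theorem A holds at $x$ whenever the base point of every tangent cone at $x$ is a pole. In particular, it holds at every regular point, and hence almost everywhere.
\end{thm}

It is natural to ask whether $U$ can always be taken to be the ball $B_r(x)$, and whether Theorem A holds for collapsing limits. The answer to both questions is negative.

\begin{thmB}
There are a non-collapsing limit $(X,x)$ of complete $4$-manifolds with $\Ric\ge-1$ and a sequence $t_j\to0$ such that $\rho(t_j,x)>t_j$. In particular, the balls $B_{t_j}(x)$ are not simply connected.
\end{thmB}

\begin{thmC}
Let $\lambda:(0,1)\to(0,\infty)$ be non-decreasing with $\lim_{t\to0}\lambda(t)=0$. There is a limit $(X,x)$ of complete $12$-manifolds with $\Ric\ge0$ such that $\rho(t,x)\ge\lambda(t)$ for all small $t$.
\end{thmC}

Thus the estimate $\rho(t,x)/t\to1$ of Pan and Wei cannot be extended to collapsing limits, and no rate can be added to Wang's theorem. We do not settle whether a collapsing limit space is locally simply connected at \textit{every} point. Theorem C shows that simply connected neighborhoods, if they always exist, cannot be comparable to balls.

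We outline the proof of Theorem A. As a ball grows, a new loop is created when two parts of its boundary meet head-on. Sormani's uniform cut technique \cite{Sor}, as used in \cite{PW}, shows that such a loop soon becomes contractible. Other loops may appear in the meantime, however, and Theorem B shows that these collisions do occur. We prevent them by changing the metric. We multiply the length element by a function that is close to $1$ and is strongly superharmonic in a thin shell near $\partial B_r(x)$. A geodesic loop that goes far enough into this shell is unstable. Hence the fundamental group of a suitable ball of the new metric is generated inside a definitely smaller ball. We iterate this down to arbitrarily small scales, where Wang's theorem applies.

The instability argument is in the spirit of Frankel's theorem \cite{Fr}. It needs a second variation formula for curves that are only locally minimizing, in a space with no smooth structure. We obtain one by letting each point of the curve diffuse for a short time. The heat flow has been used in a related way by Mondino and Semola \cite{MS}, to propagate Laplacian bounds.

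The method also strengthens \cite[Corollary 0.3]{PW}, which contracts the loops of $B_r(x)$ in $B_{Cr}(x)$ under the same assumptions.

\begin{cor}\label{half_volume}
Given $n$ and $L>1/2$, there is $C(n,L)$ with the following property. If $M$ is a complete $n$-manifold with $\Ric\ge0$ and asymptotic volume ratio at least $L$, then every ball $B_r(x)\subset M$ lies in a simply connected open subset of $B_{Cr}(x)$.
\end{cor}

The positive results are proved in Sections \ref{sec_var}--\ref{sec_main}, and the examples are built in Sections \ref{sec_glue}--\ref{sec_collapse}.

\tableofcontents

\section{A second variation inequality}\label{sec_var}

Our $\RCD(K,N)$ spaces have $1<N<\infty$ and a measure of full support. They are proper and geodesic, and they include all Ricci limit spaces. We write $d_Z$ for the distance to a point or set $Z$.

In this section $(X,d,\mm)$ is an $\RCD(-1,N)$ space. Let $P_s$ be the heat semigroup and let $P_s\delta_y$ be the heat kernel measure, with $P_0\delta_y=\delta_y$. We use three known results.

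The first is the Wasserstein estimate of Erbar, Kuwada and Sturm \cite[Theorem 3]{EKS}. It gives, for $s,s'\ge0$,
\begin{equation}\label{eks}
W_2^2(P_s\delta_y,P_{s'}\delta_{y'})\le e^{2\max\{s,s'\}}\Big(d(y,y')^2+2N(\sqrt s-\sqrt{s'})^2\Big).
\end{equation}
The second is the Laplacian comparison \cite{Gi}, which implies that $\Delta d_z\le N(1+1/d_z)$ weakly on $X\setminus\{z\}$. The third is Lisini's theorem \cite{Li}: for a $W_2$-Lipschitz curve $(\mu_t)_{t\in[0,T]}$, there is a probability measure $\Pi$ on curves $\sigma:[0,T]\to X$ of finite energy such that $\sigma(t)$ has law $\mu_t$ for every $t$ and
$$\iint_0^T|\dot\sigma|^2\,dt\,d\Pi=\int_0^T|\dot\mu_t|^2\,dt.$$

\begin{lem}\label{heat_radial}
Let $\psi\in C^{2,1}([0,\infty))$ be non-decreasing, with $\psi'$ compactly supported in $[a,\infty)$ for some $a>0$. Put $G=\psi''+N(1+a^{-1})\psi'$. There is $C=C(N,\psi,a)$ such that for every non-empty closed set $Z$, every $y\in X$, and every $s\in[0,1]$,
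$$P_s(\psi\circ d_Z)(y)\le\psi(d_Z(y))+s\,G(d_Z(y))+Cs^{3/2}.$$
\end{lem}

\begin{proof}
Let $z\in Z$ be nearest to $y$. Then $\psi\circ d_Z\le\psi\circ d_z$, with equality at $y$, so we may assume that $Z=\{z\}$. The function $f=\psi\circ d_z-\sup\psi$ is Lipschitz with compact support. Let $\phi\ge0$ be Lipschitz with compact support. Testing the Laplacian comparison with $\psi'(d_z)\phi$ and using $|\nabla d_z|=1$, we get
$$-\int\langle\nabla f,\nabla\phi\rangle\,d\mm\le\int G(d_z)\phi\,d\mm.$$
By density, this holds for all non-negative $\phi\in W^{1,2}$. We apply it to $P_u\phi$ and integrate in $u$. This gives
$$P_sf-f\le\int_0^sP_u(G\circ d_z)\,du$$
almost everywhere, and hence everywhere by continuity. Since $G$ is Lipschitz, \eqref{eks} gives $P_u(G\circ d_z)(y)\le G(d_z(y))+C\sqrt u$, and the result follows.
\end{proof}

Taking $Z=\{y\}$ and a function $\psi$ that increases from $0$ to $1$ on $[a/2,a]$, we see that for each $a>0$,
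\begin{equation}\label{tail}
P_s\delta_y\big(X\setminus B_a(y)\big)\le C(N,a)\,s^{3/2}.
\end{equation}

\begin{prop}\label{second_var}
Let $\psi\ge0$, $G$ and $Z$ be as in Lemma \ref{heat_radial}. For a curve $\sigma:[0,T]\to X$ of finite energy, put
$$\mathcal A(\sigma)=\int_0^T\Big(\tfrac12|\dot\sigma|^2+\psi(d_Z(\sigma))\Big)dt.$$
Let $\gamma$ be a Lipschitz curve that minimizes $\mathcal A$ among all sufficiently uniformly close curves with the same endpoints. Then for every Lipschitz function $\eta:[0,T]\to[0,1]$ with $\eta(0)=\eta(T)=0$,
$$I:=\int_0^T\Big(N\dot\eta^2+\eta^2|\dot\gamma|^2+\eta^2G(d_Z(\gamma))\Big)dt\ge0.$$
\end{prop}

\begin{proof}
For $s\in(0,1]$, consider the curve of measures $\mu_t=P_{s\eta(t)^2}\delta_{\gamma(t)}$. By \eqref{eks}, it is Lipschitz and
$$|\dot\mu_t|^2\le e^{2s\eta^2}\big(|\dot\gamma|^2+2Ns\dot\eta^2\big)$$
for almost every $t$. Let $\Pi_s$ be given by Lisini's theorem. It is concentrated on curves with the same endpoints as $\gamma$. Together with Lemma \ref{heat_radial}, we obtain
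\begin{equation}\label{upper}
\int\mathcal A\,d\Pi_s\le\mathcal A(\gamma)+sI+O(s^{3/2}).
\end{equation}

Let $\mathcal B$ be the set of curves with these endpoints and with $\mathcal A(\sigma)<\mathcal A(\gamma)$. By assumption, there is $a>0$ such that $\max_td(\sigma(t),\gamma(t))\ge3a$ for all $\sigma\in\mathcal B$. Since $\psi\ge0$, the curve $\gamma$ and all curves in $\mathcal B$ satisfy
$$d(\sigma(t),\sigma(t'))^2\le2\mathcal A(\gamma)|t-t'|.$$
Hence there is a finite set $F\subset[0,T]$, independent of $s$, such that each $\sigma\in\mathcal B$ has $d(\sigma(t),\gamma(t))\ge a$ for some $t\in F$. By \eqref{tail}, $\Pi_s(\mathcal B)=O(s^{3/2})$. As $\mathcal A\ge0$, it follows that
$$\int\mathcal A\,d\Pi_s\ge\mathcal A(\gamma)\big(1-\Pi_s(\mathcal B)\big)\ge\mathcal A(\gamma)-O(s^{3/2}).$$
We compare this with \eqref{upper}, divide by $s$, and let $s\to0$.
\end{proof}

\section{Balls of a conformal metric}\label{sec_conf}

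Our only topological input is the following.

\begin{thm}\cite{W2}\label{wang}
Let $X$ be an $\RCD(K,N)$ space. For any $x\in X$ and $R>0$, there is $r>0$ such that every loop in $B_r(x)$ is contractible in $B_R(x)$.
\end{thm}

It has the following standard consequence. If $U\subset X$ is open and $C\subset U$ is compact, then there is $a>0$ such that any two loops with the same base point, one of them in $C$, and at uniform distance less than $a$, are based homotopic in $U$. Indeed, after joining corresponding points of a fine subdivision by minimal geodesics, one only has to contract small quadrilaterals near $C$. This is possible by Theorem \ref{wang} and compactness.

The next proposition is the key step.

\begin{prop}\label{one_scale}
Let $X$ be an $\RCD(K,N)$ space. Suppose that $Kr^2\ge-1$, that $0<\epsilon\le(1000N)^{-2}$, and that $e(3r,x)\le\epsilon/3$. Then there is a path connected open set $U_r$ such that\\
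(1) $B_{(1+5\epsilon)r}(x)\subset U_r\subset B_{(1+6\epsilon)r}(x)$;\\
(2) the natural map $\pi_1(B_{(1+2\epsilon)r}(x),x)\to\pi_1(U_r,x)$ is onto.
\end{prop}

\begin{proof}
After rescaling, we may assume that $r=1$ and $K=-1$. Put $Z=X\setminus B_3(x)$ and $b=3-d_Z$. The function $b$ is $1$-Lipschitz, and
\begin{equation}\label{b_close}
b\le d_x\ \text{ on }X,\qquad b\ge d_x-\epsilon\ \text{ on }B_3(x).
\end{equation}

\textit{Step 1. The set $U$.} Since $216\sqrt\epsilon<1/4$, there is a non-decreasing $C^{2,1}$ function $\chi:\R\to[0,1/4]$ that is constant on $[2,\infty)$ and satisfies
$$\chi(u)=\epsilon^{-5/2}\max\{u-1,0\}^3\qquad\text{for }u\le1+6\epsilon.$$
Put $w=\sqrt{1-\chi(b)}$. Then $5/6<w\le1$, and $w=1$ on $B_1(x)$. Let $L_w(\sigma)=\int w(\sigma)|\dot\sigma|\,dt$, and let $d_w$ be the associated length metric. It is bi-Lipschitz to $d$, hence proper and geodesic. We define
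$$U=\{y\in X\ |\ d_w(x,y)<R\},\qquad R=1+5\epsilon.$$
This set is open and path connected. We have $d_w(x,y)\le d_x(y)$ for all $y$, and $d_w(x,y)\ge1+\frac56(d_x(y)-1)$ when $d_x(y)\ge1$. This proves (1).

\textit{Step 2. A shortest loop.} The group $\pi_1(U,x)$ is generated by loops with $L_w<2R$. To see this, replace a loop in $U$ by a nearby broken $d_w$-geodesic with very short edges, and join its vertices to $x$ by minimal $d_w$-geodesics. The original loop stays in $\{d_w(x,\cdot)\le R'\}$ for some $R'<R$, so the resulting triangles have $L_w<2R$.

Suppose that the image $H$ of $\pi_1(B_{1+2\epsilon}(x),x)$ is a proper subgroup. Let $\ell$ be the infimum of $L_w$ over the loops in $U$ based at $x$ whose class is not in $H$. Then $\ell<2R$. A minimizing sequence therefore eventually stays in a compact subset of $U$. After reparametrization, a subsequence converges uniformly to a loop $\gamma$ in $U$. Since nearby loops are homotopic in $U$ and $L_w$ is lower semicontinuous, we have $[\gamma]\notin H$ and $L_w(\gamma)=\ell$. For the same reason, $L_w(\sigma)\ge\ell$ for every loop $\sigma$ at $x$ that is uniformly close to $\gamma$. As $[\gamma]\notin H$, the loop $\gamma$ leaves $B_{1+2\epsilon}(x)$. By \eqref{b_close},
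\begin{equation}\label{depth}
1+\epsilon\le\max(b\circ\gamma)<1+6\epsilon.
\end{equation}

\textit{Step 3. Instability.} We parametrize $\gamma$ on an interval $[0,T]$ so that $|\dot\gamma|=w(\gamma)\le1$ almost everywhere. Then $T>2$ and $\int_0^T|\dot\gamma|^2\,dt=\ell<3$. Put $\psi(u)=\frac12(1-\chi(3-u))$, so that $\psi\circ d_Z=w^2/2$. The action in Proposition \ref{second_var} satisfies
$$\mathcal A(\sigma)=\int_0^T\tfrac12\big(|\dot\sigma|^2+w(\sigma)^2\big)dt\ge L_w(\sigma),$$
with equality for $\gamma$. Hence $\gamma$ is a local minimizer of $\mathcal A$.

The function $\psi$ is non-decreasing, and $\psi'$ is supported in $[1,2]$. Thus Proposition \ref{second_var} applies with
$$G\circ d_Z=-\tfrac12\chi''(b)+N\chi'(b).$$
On $(-\infty,1+6\epsilon]$ we have $0\le\chi'\le3\epsilon\chi''$. Since $12N\epsilon\le1$, it follows that $G\circ d_Z\le-\frac14\chi''(b)$ along $\gamma$.

Take $\eta(t)=\min\{t,1,T-t\}$. If $\chi''(b(\gamma(t)))\ne0$, then $d_x(\gamma(t))>1$, and so $\eta(t)=1$. The function $b\circ\gamma$ is $1$-Lipschitz and starts at $b(x)\le0$. Hence \eqref{depth} gives
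$$\int_0^T\eta^2\chi''(b\circ\gamma)\,dt\ge\int_0^T\chi''(b\circ\gamma)\,|(b\circ\gamma)'|\,dt\ge\chi'(1+\epsilon)=3\epsilon^{-1/2}.$$
Proposition \ref{second_var} now yields
$$0\le2N+3-\tfrac34\epsilon^{-1/2}\le2N+3-750N,$$
which is a contradiction. This proves (2).
\end{proof}

\begin{cor}\label{nested}
Let $\theta=(1+2\epsilon)/(1+5\epsilon)<1$. If the assumptions of Proposition \ref{one_scale} hold at the scales $r$ and $\theta r$, then $U_{\theta r}\subset U_r$, and $\pi_1(U_{\theta r},x)\to\pi_1(U_r,x)$ is onto.
\end{cor}

\begin{proof}
Since $(1+6\epsilon)(1+2\epsilon)\le(1+5\epsilon)^2$, we have
$$B_{(1+2\epsilon)r}(x)\subset U_{\theta r}\subset B_{(1+5\epsilon)r}(x)\subset U_r.$$
The claim follows from Proposition \ref{one_scale}(2).
\end{proof}

\section{Proof of local simple connectedness}\label{sec_main}

\begin{lem}\label{pole}
Suppose that proper length spaces $(X_i,x_i)$ converge to $(Y,o)$, where $o$ is a pole. Then $e(r,x_i)\to0$ for every $r>0$.
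\end{lem}

\begin{proof}
Let $y_i\in B_r(x_i)$ converge to $y\in Y$. Take a ray from $o$ through $y$, let $z$ be its point at distance $2r$ from $o$, and let $z_i\to z$. For large $i$, a minimal geodesic from $y_i$ to $z_i$ contains a point $z_i'$ with $d(x_i,z_i')=r$. Since $d(z_i',z_i)\ge d(x_i,z_i)-r$, we have
$$d(x_i,y_i)+d(y_i,z_i')-r\le d(x_i,y_i)+d(y_i,z_i)-d(x_i,z_i)\to0.$$
Every sequence $y_i\in B_r(x_i)$ has a convergent subsequence, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_pole}]
Put $\epsilon=3\delta$. Proposition \ref{one_scale} applies at every scale in $(0,r]$, and $U=U_r$ lies between the two required balls. By Corollary \ref{nested}, the map $\pi_1(U_{\theta^kr},x)\to\pi_1(U,x)$ is onto for every $k$. By Theorem \ref{wang}, this map is trivial when $k$ is large. Therefore $U$ is simply connected.

If the base point of every tangent cone at $x$ is a pole, then $e(t,x)\to0$ as $t\to0$, by Gromov compactness and Lemma \ref{pole}. So the first part applies with $\delta$ arbitrarily small, once $r$ is small. At a regular point all tangent cones are Euclidean, and almost every point is regular \cite{MN}.
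\end{proof}

\begin{proof}[Proof of Theorem A]
Every tangent cone of $X$ is a metric cone whose base point is its vertex \cite{CC2,DG}. The vertex is a pole, so Theorem \ref{main_pole} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_local}]
We show that a neighborhood of $x$ is isometric to an open subset of an $\RCD$ space, by a time change as in \cite{St}. Let $x_i\to x$. By \cite[Theorem 6.33]{CC1}, for large $i$ there is a smooth function $\varphi:M_i\to[0,1]$ that equals $1$ on $B_{1/4}(x_i)$, is supported in $B_{1/2}(x_i)$, and satisfies $|\nabla\varphi|+|\Delta\varphi|\le C(n)$. On the component of $\{\varphi>0\}$ containing $x_i$, put
$$u=-\log\varphi,\qquad\tilde g=e^{2u}g,\qquad f=(n-2)u.$$
The metric $\tilde g$ is complete because $\varphi$ is Lipschitz. The formulas for a conformal change give
$$\Ric_{\tilde g}+\nabla^2_{\tilde g}f-df^2=\Ric_g-(\Delta_gu)g-(n-1)(n-2)\,du^2\ge-C'(n)\tilde g.$$
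Thus $(\tilde g,e^{-f}\vol_{\tilde g})$ is $\RCD(-C'(n),n+1)$. After normalizing the measures, a subsequence converges to a space $(X',x')$ of the same class, in which $B_{1/8}(x')$ is isometric to $B_{1/8}(x)$. The tangent cones at $x$ are metric cones by \cite{CC1,CC2}. We conclude by applying Theorem \ref{main_pole} to $X'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{half_volume}]
Suppose the contrary. After rescaling, there are manifolds $(M_i,x_i)$ as in the statement with no simply connected open set between $B_1(x_i)$ and $B_i(x_i)$. The volume ratio of $B_t(x_i)$ is monotone in $t$, with values in $[L,1]$. Hence there are $r_i\in[1,\sqrt i]$ and $\Lambda_i\to\infty$ such that its variation on $[r_i/\Lambda_i,\Lambda_ir_i]$ tends to $0$. By \cite{CC1}, a subsequence of $(r_i^{-1}M_i,x_i)$ converges to a metric cone based at its vertex.

Fix $\epsilon=(1000n)^{-2}$ and an integer $k$. By Lemma \ref{pole} and Corollary \ref{nested}, for large $i$ the group $\pi_1(U_{r_i},x_i)$ is generated by loops in $B_{2\theta^kr_i}(x_i)$. By \cite[Corollary 0.3]{PW}, these loops are contractible in the concentric ball of radius $2C_0\theta^kr_i$, where $C_0=C_0(n,L)$. If $2C_0\theta^k<1$, then $U_{r_i}$ is simply connected, a contradiction.
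\end{proof}

\section{Gluing along cones}\label{sec_glue}

We collect the tools for the two examples. The ideas in this section are known, and we give the statements in the form that we need. All pieces are $4$-dimensional. We write $g_{S^3}$ for the unit round metric. Second fundamental forms are taken with the sign that makes a Euclidean ball convex.

A boundary component is \textit{conical of type $h$ and radius $r_0$} if it has a collar isometric to a one-sided neighborhood of $\{r=r_0\}$ in the cone $dr^2+r^2h$. It is \textit{outer} if $r\le r_0$ on the collar, and \textit{inner} otherwise. An outer and an inner component of the same type glue smoothly after rescaling. We will often use that a warped product $dr^2+\varphi(r)^2h$ has $\Ric\ge0$ if $\varphi''\le0$ and $\Ric_h\ge2(\varphi')^2h$, and that it then has $\Ric>0$ wherever $\varphi''<0$.

\begin{lem}[{\cite[Section 4]{Per}, \cite[Theorem 2]{BWW}}]\label{perelman}
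Suppose that two manifolds have isometric compact boundary components, that $\Ric>0$ near these components, and that the sum of the second fundamental forms is positive definite. Then the metric on the union can be smoothed in an arbitrarily small neighborhood of the seam, keeping $\Ric>0$ there.
\end{lem}

The smoothing only interpolates the metrics of the parallel hypersurfaces. It is therefore $C^0$-small and preserves symmetries. Since the inequalities are strict, we may also glue a fixed piece to a far-out member of a sequence of pieces, provided that the boundary data of the sequence converge smoothly to data satisfying the assumptions. For this, one first perturbs the fixed piece to match the boundary metrics.

The next lemma is a version of \cite[Lemma 2.1]{CN}.

\begin{lem}\label{neck}
Let $h_s$, $s\in[0,1]$, be a smooth path of metrics on $S^3$ with constant volume and $\Ric_{h_s}>2h_s$. For any $c\in(0,1)$, there is a metric of $\Ric\ge0$ on $S^3\times[0,1]$ with an inner conical boundary of type $h_0$ and an outer conical boundary of type $c^2h_1$. If the path is invariant under a compact group, then so is this metric.
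\end{lem}

\begin{proof}
By Moser's argument, which can be done equivariantly, we may assume that all $h_s$ have the same volume form. We may also assume that $h_s$ is constant near $s=0$ and $s=1$. For small $\tau>0$, put $\mu=\tau^{3/2}$ and consider
$$dr^2+\varphi(r)^2h_{\tau\log r},\qquad\varphi(r)=r^{1-\mu},\qquad r\in[1,e^{1/\tau}].$$
The level sets have shape operator $r^{-1}\big((1-\mu)I+\tau A\big)$, where $A=\frac12h_s^{-1}\partial_sh_s$ is trace free. Also $e^{-\sqrt\tau}\le\varphi/r\le1$. Choose $c_0>0$ with $\Ric_{h_s}\ge(2+c_0)h_s$. For a unit vector $v$ tangent to a level set, the Riccati, Codazzi and Gauss equations give
$$r^2\Ric(\partial_r,\partial_r)=3\mu(1-\mu)-O(\tau^2),\qquad r^2\Ric(\partial_r,v)=O(\tau),$$
$$r^2\Ric(v,v)\ge c_0-O(\tau).$$
Since $\mu/\tau^2\to\infty$, we have $\Ric>0$ for small $\tau$. Moreover $c<\varphi'<1$. It remains to extend $\varphi$ concavely at both ends, so that it becomes linear with slope $1$ at the inner end and slope $c$ at the outer end.
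\end{proof}

Finally, we recall the local deformation of Gao and Yau \cite{GY}. Let $g_0,g_1$ be metrics with $g_1-g_0=O(|\xi|^2)$, where $\xi$ denotes normal coordinates to a point or to a compact arc. Choose cutoffs $\zeta_k(|\xi|)\in[0,1]$, equal to $1$ near $\xi=0$, with shrinking supports, and such that
$$\sup\big(|\xi||\zeta_k'|+|\xi|^2|\zeta_k''|\big)\to0.$$
Slowly varying functions of $\log|\xi|$ have these properties. The metrics $(1-\zeta_k)g_0+\zeta_kg_1$ converge to $g_0$ in $C^1$. Their second derivatives are the corresponding convex combinations, up to $o(1)$. Hence
\begin{equation}\label{gao_yau}
\Ric_{(1-\zeta_k)g_0+\zeta_kg_1}=(1-\zeta_k)\Ric_{g_0}+\zeta_k\Ric_{g_1}+o(1).
\end{equation}

\begin{lem}\label{puncture}
Let $q$ be a smooth point or an isolated orbifold point, with link $S^3/\Gamma$, and suppose that $\Ric>0$ at $q$. One can remove a small ball around $q$ and change the metric nearby, keeping $\Ric\ge0$ there, so as to create an inner conical boundary of type $c^2g_{S^3/\Gamma}$ for some $c\in(0,1)$.
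\end{lem}

\begin{proof}
By \eqref{gao_yau} in normal coordinates, we may assume that the metric is $dr^2+\sin^2r\,g_{S^3/\Gamma}$ for $r\le2a$, with $a$ small. Take $c\in(\cos a,1)$. On $[a/2,2a]$, replace $\sin r$ by a concave function that agrees with it on $[a,2a]$ and has slope $c$ near $a/2$. This function is at least $\sin a-a/2>0$.
\end{proof}

\section{Small balls that are not simply connected}\label{sec_balls}

We prove Theorem B. As in Menguy's example \cite{Men}, we insert infinitely many small pieces along a singular edge, using a variant of Perelman's neck \cite{Per}. Here each piece is a ball, and its purpose is to create a geodesic loop. We then make this loop stable.

Use coordinates $(s,y)\in\R\times\R^3$, and let $x$ be the origin. For a smooth function $\psi$ with compact support in $\R^4\setminus\{x\}$ and $10|\nabla^2\psi|\le1$, put
$$F_\psi(s,y)=10\sqrt{|y|^2+\psi^2}+s^2+|y|^2.$$
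The square root is the maximum of $\langle v,y\rangle+a\psi$ over $|v|^2+a^2=1$. Hence $F_\psi$ is uniformly convex, and its graph has positive curvature wherever it is smooth. We call a length metric on $\R^4$ \textit{admissible} if there is a compact set $C\not\ni x$ such that the metric is smooth with $\Ric\ge-1$ near $C$, and is induced by the graph of some $F_\psi$ away from $C$.

An admissible metric is a limit of smooth complete metrics with $\Ric\ge-1$. Indeed, take a smooth function $\vartheta$ that vanishes near $C$, is positive on the singular set, and equals $1$ outside a compact set. Replace $\psi^2$ by $\psi^2+\kappa^2\vartheta^2$ and let $\kappa\to0$. The new functions are convex for small $\kappa$, and intrinsic distances on convex graphs are continuous under uniform convergence.

\begin{prop}\label{one_loop}
Any admissible metric can be changed, in an arbitrarily small neighborhood of $x$ and with an arbitrarily small change of distances, to an admissible metric with the following property. In this neighborhood there are a loop $\gamma$ and an embedded closed $3$-disk $D$ such that $\gamma$ crosses the interior of $D$ exactly once, transversally, and
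$$\max_\gamma d_x<\min_{\partial D}d_x.$$
\end{prop}

\begin{proof}
We work in a small ball around $x$, where the metric is that of the graph of $F_0$. The group $O(3)$ acts on the variable $y$, and we call its fixed point set the \textit{axis}. Fix a small $s_0>0$. All changes will take place in a neighborhood of $x$ whose diameter stays $O(s_0)$, so all distances will change by $O(s_0)$.

\textit{Step 1. A cone point.} Take an $O(3)$-invariant cutoff that equals $1$ within distance $0.6s_0$ of $(s_0,0)$ and vanishes beyond distance $0.7s_0$. We add to $\psi$ the product of this cutoff with $\epsilon(s-s_0)$, where $\epsilon>0$ is very small. The blow-ups of the graph at $(s_0,0)$ converge, smoothly away from the vertex, to the cone $z=10\sqrt{|y|^2+\epsilon^2s^2}+2s_0s$. After a rotation of the $(s,z)$-plane, this cone becomes
$$z=\sqrt{\alpha^2|y|^2+\beta^2s^2},\qquad\alpha>9,\quad0<\beta<\alpha.$$
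Let $h$ be the metric of its link. The links of these cones are strictly convex hypersurfaces of $S^4$, so they have sectional curvature greater than $1$. By the Crofton formula, their volume increases when $\alpha$ or $\beta$ decreases. Comparing with $\beta=0$, we get
$$\vol(h)\le(1+\alpha^2)^{-1}\vol(g_{S^3})<\vol(g_{S^3})/82.$$
Now decrease $\alpha$ to $\beta$, and scale the links down to constant volume. This gives an $O(3)$-invariant path of metrics with $\Ric>2$ that joins $h$ to a round sphere of radius less than $1/4$.

\textit{Step 2. A pocket.} Multiply this path by $(1+2\kappa)^2$, with $\kappa>0$ small. Lemma \ref{neck} gives a cylinder of $\Ric\ge0$ with an outer boundary of type $(1+\kappa)^2h$ and an inner boundary of type $c^2g_{S^3}$, where $c<1/4$. We close the inner end by a rotationally symmetric ball with center $p$, whose warping function is concave and has slope $c$ on a long final interval. This ball contains a distance sphere $S$ about $p$ with $\mathrm{diam}(S)<d(p,S)$, because $\pi c<1$.

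At the outer end we attach a short collar $dr^2+\varphi^2h$, with $\varphi$ concave, and with $\varphi'>1$ and $\varphi''<0$ at its far end. After scaling, the resulting ball has boundary metric $h$, principal curvatures greater than $1$, and $\Ric>0$ near the boundary. By Lemma \ref{perelman}, an arbitrarily small copy of it can replace a small ball around the cone point. The new metric is admissible and $O(3)$-invariant near $x$, and the axis passes through $p$.

\textit{Step 3. A geodesic loop.} Every path from $x$ to $p$ meets $S$, so
$$d_x(p)\ge\min_Sd_x+d(p,S)>\max_Sd_x.$$
The point $q=(3s_0/2,0)$ has $d_x(q)>d_x(p)$, provided that $\epsilon$ and the pocket are small. The arc of the axis from $p$ to $q$ consists of smooth points and crosses $S$. Therefore $d_x$ attains its minimum on this arc at an interior point $m$. Put $t=d_x(m)$.

By the first variation formula, a minimal geodesic from $x$ to $m$ is perpendicular to the axis at $m$. Together with its image under $-I\in O(3)$, it forms a geodesic loop $\gamma:[0,2t]\to\R^4$ with both halves minimal. Minimal geodesics do not branch, since the space is locally either smooth or a convex hypersurface. Hence the two halves meet only at $x$ and $m$. In particular, they meet the axis only at these points, and $\gamma|_{(0,2t)}$ is an embedded curve in the smooth part.

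Near $x$, the space is the warped product with fiber $S^2$ and warping function $\varrho=|y|$ over the half $\{\varrho\ge0\}$ of the smooth surface $z=10\varrho+s^2+\varrho^2$. This half has strictly convex boundary near the origin. So near $x$, the function $d_x$ is the distance from the origin in the smooth surface. For small $u>0$, its Hessian on $\dot\gamma(u)^\perp$ is therefore positive in the direction of the surface, and equals $\dot\varrho/\varrho$ in the two directions of the fiber. Since $\varrho(\gamma(u))>0$ and $\varrho(x)=0$, we can fix a small $t_0>0$ such that this Hessian $H$ is positive definite at $\gamma(t_0)$.

\textit{Step 4. Flattening a tube.} Let $g$ be the current metric and let $(u,\xi)\in(0,2t)\times\R^3$ be Fermi coordinates along $\gamma$. Put $g_E=du^2+|d\xi|^2$. Then
$$g=g_E+O(|\xi|^2),\qquad g^{uu}=1+\langle R(u)\xi,\xi\rangle+O(|\xi|^3),$$
where $R(u)$ is the Jacobi operator along $\gamma$. We make all choices invariant under $-I$, which reverses $\gamma$, so it suffices to discuss the first half.

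Multiply $g$ by a function that is at least $1$, is $C^2$-close to $1$, and equals $1$ outside a small neighborhood of $m$. We choose it of the form $1+\omega(u)|\xi|^2$ near $\gamma$, with $\omega\ge0$ and $\omega(t)>0$. The new metric $g_0$ has $\Ric\ge-1/2$ near $\gamma$, and it has the same expansions with $R_0=R-\omega I$ in place of $R$. The two halves of $\gamma$ are now the only minimal geodesics from $x$ to $m$.

Since $\gamma|_{[0,t]}$ is $g$-minimal, the index form
$$\langle HY(t_0),Y(t_0)\rangle+\int_{t_0}^t\big(|Y'|^2-\langle RY,Y\rangle\big)du,\qquad Y(t)=0,$$
is non-negative. Its null vectors are Jacobi fields, so it becomes positive definite when $R$ is replaced by $R_0$. Thus the solution of $A'+A^2+R_0=0$ with $A(t_0)=H$ exists up to and slightly beyond $t$. Perturbing it, we get symmetric matrices $A_0(u)$ on an interval $[t_0,t+\sigma]$ with
$$A_0'+A_0^2+R_0<0,\qquad A_0(t_0)<H.$$

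Let $\chi(u)\in[0,1]$ be supported in $(t_0,2t-t_0)$ and equal to $1$ except very near the two ends. The solution of $A'+A^2=0$ with $A(t_0)=H$ stays positive definite. By continuous dependence, there are symmetric matrices $A_1(u)$ on $[t_0,t+\sigma]$ with
$$A_1'+A_1^2+(1-\chi)R_0<0,\qquad A_1(t_0)<H,\qquad A_1(t)>0.$$
With $\zeta_k$ as in \eqref{gao_yau}, put
$$\hat g_k=(1-\zeta_k\chi)g_0+\zeta_k\chi\,g_E.$$
Along the curve $\gamma$, the metric $(1-\chi)g_0+\chi g_E$ has Ricci tensor $(1-\chi)\Ric_{g_0}$. So by \eqref{gao_yau}, $\hat g_k$ is admissible for large $k$. The length of $\gamma$ is unchanged, and hence $\gamma$ stays within $\hat g_k$-distance $t$ of $x$.

\textit{Step 5. A calibration.} Put
$$A=(1-\zeta_k)A_0+\zeta_kA_1,\qquad\Phi_k=u+\tfrac12\langle A\xi,\xi\rangle.$$
Since $A^2\le(1-\zeta_k)A_0^2+\zeta_kA_1^2$ and $\sup|\xi||\zeta_k'|\to0$, there are $c',C>0$ independent of $k$ such that
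\begin{align*}
|\nabla\Phi_k|^2_{\hat g_k}&\le1+\big\langle\big(\partial_uA+A^2+(1-\zeta_k\chi)R_0\big)\xi,\xi\big\rangle+o(1)|\xi|^2+C|\xi|^3\\
&\le1-(c'-o(1))|\xi|^2+C|\xi|^3.
\end{align*}
After shrinking $\sigma$, we have $|\nabla\Phi_k|_{\hat g_k}\le1$ on $\mathcal T=\{t_0\le u\le t+\sigma,\ |\xi|\le\sigma\}$ for all large $k$. We may also assume that $\Phi_k\le d_x$ on the face $\{u=t_0\}$ of $\mathcal T$. This is because $A_0(t_0),A_1(t_0)<H$, and because Step 4 does not change the metric on a ball about $x$ of radius slightly larger than $t_0$.

Let $D_k=\{u=t,\ |\xi|\le\delta_k\}$, where $\delta_k\to0$ is so small that $\zeta_k=1$ on $D_k$. Then $\Phi_k>t$ on $\partial D_k$. Consider a $\hat g_k$-minimal geodesic from $x$ to a point of $\partial D_k$. For large $k$ it is uniformly close to one of the halves of $\gamma$, say the first. It therefore ends with an arc in $\mathcal T$ that starts on $\{u=t_0\}$. So its length is at least the value of $\Phi_k$ at its endpoint, which exceeds $t$. The metric $\hat g_k$ and the disk $D_k$ have the required properties.
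\end{proof}

\begin{proof}[Proof of Theorem B]
Starting from the graph of $F_0$, we apply Proposition \ref{one_loop} repeatedly, in neighborhoods that shrink to $x$. We make the changes so small that the distances converge uniformly and all earlier strict inequalities persist in the limit. The limit $X$ is homeomorphic to $\R^4$. By a diagonal argument, it is a limit of complete $4$-manifolds with $\Ric\ge-1$. These do not collapse, because they converge smoothly on an open subset of $B_1(x)$ away from the axis.

We obtain loops $\gamma_j$, disks $D_j$, and radii $t_j\to0$ with
$$\max_{\gamma_j}d_x<t_j<\min_{\partial D_j}d_x.$$
The loop $\gamma_j$ has linking number $\pm1$ with $\partial D_j$, so it is not contractible in $X\setminus\partial D_j$. Hence $\rho(t_j,x)\ge\min_{\partial D_j}d_x>t_j$.
\end{proof}

\section{Contractibility in collapsing limit spaces}\label{sec_collapse}

We prove Theorem C. We build one piece that carries an essential loop, surround it by an arbitrarily long conical neck, and use a second piece to return to a cone over a sphere. The process can then be repeated. To widen a thin cone we use a collapsing $S^2$ factor, an idea that we take from Hupp, Naber and Wang \cite{HNW} (see also \cite{Zh}).

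For a positive function $v$ on $(M,g)$, put
$$\Ric_v=\Ric-2v^{-1}\nabla^2v.$$
The warped product $g+\kappa^2v^2g_{S^2}$ has horizontal Ricci tensor $\Ric_v$, no mixed terms, and vertical Ricci curvature $(\kappa v)^{-2}-\Delta v/v-|\nabla v|^2/v^2$. Suppose that $M$ is complete, $\Ric_v\ge0$, and $v$ is constant outside a compact set. Letting $\kappa\to0$, we see that $M$ is a limit of complete $6$-manifolds with $\Ric\ge0$.

\begin{lem}\label{widen}
For any $c_1,c_2\in(0,1)$, there are a metric and a function $v$ on $S^3\times[0,1]$ with $\Ric_v\ge0$ such that the inner and outer boundaries are conical of types $c_1^2g_{S^3}$ and $c_2^2g_{S^3}$, and $v$ is constant near each of them.
\end{lem}

\begin{proof}
For $dr^2+\varphi(r)^2g_{S^3}$ and $v=v(r)$, the eigenvalues of $\Ric_v$ are
$$-3\frac{\varphi''}{\varphi}-2\frac{v''}{v},\qquad-\frac{\varphi''}{\varphi}+2\frac{1-(\varphi')^2}{\varphi^2}-2\frac{\varphi'v'}{\varphi v}.$$
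On $[1,4]$, choose a positive concave $\varphi$ with $\varphi'=c_1$ near $1$, $\varphi''<0$ on $[2,3]$, and $\varphi=0.9c_1r$ near $4$. For $r\ge4$, put $\varphi=r\beta(\tau\log(r/4))$. Here $\beta$ is a fixed smooth monotone function that equals $0.9c_1$ near $0$ and $c_2$ on $[1,\infty)$. Let $R=4e^{1/\tau}$.

Define $v$ by $rv'/v=\alpha\zeta(r)$, where $\zeta$ increases from $0$ to $1$ on $[2,3]$, equals $1$ on $[3,R]$, decreases to $0$ on $[R,R+1]$, and vanishes elsewhere. Then
$$r^2v''/v=\alpha r\zeta'-\alpha\zeta(1-\alpha\zeta).$$
For $0<\alpha<1$, we thus have $v''\le0$ outside $[2,3]$. Fix $\alpha<\min\{1,\inf\beta^{-2}-1\}$ so small that both eigenvalues are non-negative on $[1,4]$. On $[4,R]$, the eigenvalues multiplied by $r^2$ are
$$2\alpha(1-\alpha)+O(\tau),\qquad2(\beta^{-2}-1-\alpha)+O(\tau).$$
They are positive for small $\tau$. On $[R,R+2]$ we have $\varphi=c_2r$ and $v''\le0$, and both eigenvalues are again non-negative.
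\end{proof}

Let $\Sigma=S^3/\Z_4$, where $\Z_4$ acts on $\mathbb C^2$ by multiplication by $i$. Let $g_\Sigma$ be its metric of curvature $1$.

\begin{lem}\label{outer_piece}
There are $c_0,c_1\in(0,1)$ and a compact connected manifold with $\Ric\ge0$ whose boundary consists of an inner conical component of type $c_0^2g_\Sigma$ and an outer conical component of type $c_1^2g_{S^3}$.
\end{lem}

\begin{proof}
Let $D$ be the hemisphere $dt^2+\sin^2t\,d\vartheta^2$, $t\le\pi/2$. Let $S^1$ act on $S^3\times D$ with weights $(1,4)$ on $S^3\subset\mathbb C^2$, and by rotation with weight $1$ on $D$. The action is free except on one orbit. This orbit has isotropy group $\Z_4$, which acts on the slice $\mathbb C^2$ by multiplication by $i$. So the quotient $O$ is an orbifold with one singular point, whose link is $\Sigma$.

The Killing field $\xi$ of the action on $S^3$ has no zeros. Hence each horizontal space projects onto $TD$, and its projection to $TS^3$ has rank at least $2$. Every non-zero horizontal vector therefore lies in a horizontal plane of positive curvature. By O'Neill's formula, $O$ has $\sec\ge0$ and $\Ric>0$.

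Replace $g_{S^3}$ by $(1+\tau t^2)^2g_{S^3}$, with $\tau>0$ small. Then $\Ric>0$ persists. The boundary of $O$ becomes strictly convex, since $\partial_\vartheta$ is not horizontal. Up to scale, its metric $h$ belongs to the family
$$g_{S^3}-\frac{a^2\,\xi^\flat\otimes\xi^\flat}{1+a^2|\xi|^2},\qquad a\ge0.$$
For $a>0$ these are quotients of $S^3\times S^1$ in which the horizontal spaces project isomorphically to $TS^3$, so they have positive curvature. Letting $a$ decrease to $0$ and rescaling, we get a path $h_s$ of constant volume and positive curvature from $h$ to a round metric.

Choose $\kappa>0$ such that $\Ric_{h_s}>8\kappa^2h_s$ and all principal curvatures of $\partial O$ exceed $2\kappa$. By Lemma \ref{perelman}, we can attach a collar $dr^2+\varphi^2h$ with $\varphi(0)=1$ and $\varphi''(0)<0$, in which $\varphi'$ decreases from $2\kappa$ to the constant $\kappa$. We then attach the cylinder of Lemma \ref{neck} for the path $\kappa^2h_s$. Finally, we apply Lemma \ref{puncture} at the singular point.
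\end{proof}

\begin{lem}\label{inner_piece}
For any $c_0\in(0,1)$, there are $c_2\in(0,1)$ and a compact connected manifold $P$ with $\Ric\ge0$ and $\pi_1(P)=\Z_2$ whose boundary consists of an inner conical component of type $c_2^2g_{S^3}$ and an outer conical component of type $c_0^2g_\Sigma$.
\end{lem}

\begin{proof}
View $S^3$ as the unit quaternions, and let $\sigma_1,\sigma_2,\sigma_3$ be the left invariant coframe dual to $i,j,k$. The Eguchi-Hanson metric \cite{EH}
$$g=(1-r^{-4})^{-1}dr^2+r^2(1-r^{-4})\sigma_1^2+r^2(\sigma_2^2+\sigma_3^2)$$
on $(1,\infty)\times S^3/\{\pm1\}$ is Ricci flat. It is completed smoothly by adding the sphere $S^2=S^3/\{e^{i\vartheta}\}$ at $r=1$. Right multiplication by $j$ is a free isometric involution, which acts antipodally on this sphere. The quotient $E$ retracts onto $\R P^2$, and it is asymptotic to the cone over $S^3/\langle j\rangle\cong\Sigma$.

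The function $r$ is smooth on $E$. The metrics of its level sets increase with $r$, and its second derivative along radial geodesics is $2r^{-5}$. So $\nabla^2r\ge0$ and $\Delta r>0$. The metric $e^{-2\tau r}g$ has Ricci tensor $\tau(2\nabla^2r+\Delta r\,g)+O(\tau^2)$, which is positive on $E_R=\{r\le R\}$ for small $\tau>0$. Let $R\to\infty$, and let $\tau\to0$ fast enough. After scaling by $R^{-2}$, the boundary metrics of $E_R$ converge to $g_\Sigma$ and the principal curvatures converge to $1$.

By Lemma \ref{perelman}, for large $R$ we can attach a fixed collar $dr^2+\varphi^2g_\Sigma$ with $\varphi(0)=1$ and $\varphi''(0)<0$, in which $\varphi'$ decreases from $(1+c_0)/2$ to the constant $c_0$. We then apply Lemma \ref{puncture} at an interior point of $E_R$. Neither operation changes the fundamental group.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $c_0,c_1$ from Lemma \ref{outer_piece}, and then $c_2$ and $P$ from Lemma \ref{inner_piece}. Let $Q$ be the union of the pieces from Lemmas \ref{outer_piece} and \ref{widen}. It has $\Ric_v\ge0$, an inner boundary of type $c_0^2g_\Sigma$, and an outer boundary of type $c_2^2g_{S^3}$. We scale $P$ and $Q$ so that their outer boundaries have radius $1$. Let $p$ and $q$ be the radii of their inner boundaries.

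Let $a_j>0$ be any sequence with $a_{j+1}\le\theta a_j$, where $\theta=\min\{1,pq\}/2$, and put $b_j=a_{j+1}/p\le qa_j/2$. We start with the end $\{r\ge a_1\}$ of the cone of type $c_2^2g_{S^3}$. Going inward, we attach for $j=1,2,\dots$ the three pieces
$$a_jQ,\qquad N_j=\{b_j\le r\le qa_j\}\subset\big(dr^2+c_0^2r^2g_\Sigma\big),\qquad b_jP.$$
The types and radii match at every seam. We multiply the functions $v$ by constants so that they also match, and take $v$ constant on the other pieces. The three pieces with index $j$ have total diameter at most $Ca_j$, where $C$ does not depend on the sequence. So the completion $Y$ is obtained by adding one point $y$.

If we stop after finitely many steps and close the inner boundary by a rotationally symmetric ball of $\Ric\ge0$, we get a complete manifold with $\Ric_v\ge0$ and with $v$ constant outside a compact set. These manifolds converge to $Y$. Hence $Y$ is a limit of complete $6$-manifolds with $\Ric\ge0$.

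Let $\Omega_j$ be the union of $N_j$ and everything inside it. The connected double cover of $N_j\cup b_jP$ is trivial over the inner boundary $S^3$, so it extends to a cover of $\Omega_j$. Therefore an essential loop of $b_jP$ is not contractible in $\Omega_j$. This loop lies within distance $O(a_{j+1})$ of $y$, while $\Omega_j$ contains $B_{qa_j/2}(y)$. After enlarging $C$, we conclude that
\begin{equation}\label{bar}
\rho(t,y)\ge a_j/C\qquad\text{whenever }t\ge Ca_{j+1}.
\end{equation}

Now choose $u_k>0$ inductively, with $Cu_1<1$, such that
$$u_{k+1}\le\theta u_k,\qquad\lambda(Cu_{k+1})\le u_k/C.$$
Let $(Y,y)$ and $(Y',y')$ be the spaces built from the even and the odd terms of this sequence. Then $X=Y\times Y'$ is a limit of complete $12$-manifolds with $\Ric\ge0$. Put $x=(y,y')$. The inclusions of the factors and the projections onto them are $1$-Lipschitz, so
$$\rho(t,x)\ge\max\{\rho(t,y),\rho(t,y')\}.$$
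For $t\in[Cu_{k+2},Cu_{k+1}]$, inequality \eqref{bar} applied to one of the two factors gives
$$\rho(t,x)\ge u_k/C\ge\lambda(Cu_{k+1})\ge\lambda(t).$$
These intervals cover $(0,Cu_2]$, which proves the theorem.
\end{proof}

\end{document}
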